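\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}

\def\bF{{\mathbb F}}
\def\bZ{{\mathbb Z}}
\def\del{{\partial}}
\def\HFK{\widehat{HFK}}
\def\HFL{\widehat{HFL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Knots with two lens space surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract.}
The cyclic surgery theorem allows a non-torus knot in the three-sphere at most two lens space surgeries.
We determine, up to isotopy, every knot that has two.
With one exception they come from the Berge manifold.
This proves the Berge conjecture for these knots and settles the three-sphere case of a conjecture of Baker, Doleshal, and Hoffman.
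\medskip

\section{Introduction.}

A \emph{lens space surgery} on a knot $\kappa \subset S^3$ is a Dehn surgery whose result is a lens space other than $S^3$ or $S^1\times S^2$.
Knots with such a surgery are the original examples of L-space knots \cite{OS05}.
Berge observed that every doubly primitive knot has one, and that the dual knot in the lens space is then a $(1,1)$ knot \cite{Ber18}.
The Berge conjecture asserts that all integer lens space surgeries arise in this way.
Greene determined the lens spaces, homology classes, and knot Floer homology groups that occur \cite{Gre13}.
Identifying the knots themselves has proved harder.
This has been done for satellite knots \cite{BL89,Wan89,Wu90}, for tunnel number one knots \cite{LMP}, for slopes at least $4g(\kappa)-1$ \cite{Bak06}, and for knots of genus at most five \cite{SS26}.

Our subject is the extreme case of the cyclic surgery theorem \cite{CGLS87}.
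That theorem says that a knot other than a torus knot has at most two lens space surgeries, and that when it has two, their slopes are consecutive integers.
Fintushel and Stern found the first example with two, the pretzel knot $P(-2,3,7)$ \cite{FS80}.
It is the inclusion into $S^3$ of the 1-bridge braid $K(7,4,2)\subset S^1\times D^2$, whose exterior is the Berge manifold \cite{Ber91,GLV18}.
Let $B_n$ denote the knot obtained from it by giving the solid torus $n \in \bZ$ full twists.
It has lens space surgeries of orders $|49n+18|$ and $|49n+19|$.
One further example is known.
The two $(\pm1)$-surgeries on the unknotted component of the pretzel link $P(-2,3,8)$ turn the other component into $B_0$ and into a knot that we call $W$.
The lens space surgeries on $W$ have orders $31$ and $32$; see \cite{BDH14}.

Our main result is that there are no others.

\begin{thm}
\label{thm:main}
A knot in $S^3$ that is not a torus knot has two lens space surgeries if and only if, up to mirroring, it is isotopic to $W$ or to $B_n$ for some $n\in\bZ$.
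\end{thm}

\noindent
Baker, Doleshal, and Hoffman proposed a list of all manifolds with three lens space fillings, counting $S^3$ as a lens space \cite[Conjecture 2]{BDH14}.
Theorem \ref{thm:main} confirms it whenever one of the fillings is $S^3$.
They proved Theorem \ref{thm:main} for knots that are already known to be doubly primitive \cite[Theorem 10]{BDH14}, and we use that result in the last step.
It was also known for fillings of the minimally twisted five-chain link \cite{ALR18,BDH14}.

We derive Theorem \ref{thm:main} from a numerical criterion for the dual knot to be a $(1,1)$ knot.
Write $\|j\|$ for the distance from an integer $j$ to the nearest multiple of $p$.

\begin{defin}
Suppose that $p$-surgery on a knot of genus $g$, with $p$ a positive integer, is a lens space with genus one splitting $V_1\cup V_2$.
The {\bf slack} of the surgery is $m=p-2g+1$.
Its {\bf core degrees} are $k_i=\|C_i\cdot F\|$, where $C_i$ is a core of $V_i$ lying in the knot exterior and $F$ is a Seifert surface.
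\end{defin}

\noindent
The core degrees depend only on the homology class of the dual knot.
They are $\|k\|$ and $\|k^{-1}\|$, where $k \pmod p$ is the parameter used in \cite{Gre13}.

\begin{thm}
\label{thm:criterion}
Suppose that $p$-surgery on a hyperbolic knot is a lens space, that $k_2<m$, and that either $k_1<m$ or else
\begin{equation}
\label{eq:star}
k_1\le 2m-6 \quad\textup{and}\quad \|\ell k_1\|>k_1-m \ \textup{ for } 2\le \ell\le p/m.
\end{equation}
Then the dual knot is a $(1,1)$ knot.
\end{thm}

\noindent
For the knots $B_n$ the ratio $p/g$ tends to $7/3$, well below the range of Baker's theorem \cite{Bak06}.
Like his proof, ours starts from thin position and the intersection of a Heegaard torus with $F$.
We use it only to find a family of parallel arcs in $F$ that run once around a core.
Sutured Floer homology then shows that the dual knot crosses a meridian disk of the complementary solid torus always in the same direction, and an outermost disk argument finishes the job.

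Section \ref{sec:criterion} proves Theorem \ref{thm:criterion}.
Section \ref{sec:two} uses changemaker lattices to show that the criterion applies to every hyperbolic knot with two lens space surgeries, and deduces Theorem \ref{thm:main}.

We do not prove the Berge conjecture in general, since the core degrees can be much larger than the slack.
The conjecture of Baker, Doleshal, and Hoffman also remains open when no filling is $S^3$.

\section{Proof of the criterion.}
\label{sec:criterion}

We assume the hypotheses of Theorem \ref{thm:criterion} throughout this section.
Let $Y$ denote the lens space, $K\subset Y$ the dual knot, $M$ its exterior, and $F\subset M$ a Seifert surface of minimal genus.
A \emph{meridian} in $\del M$ means a meridian of $K$.
It meets $\del F$ in $p$ points of the same sign.
Thus $m=p+\chi(F)$ and $2\le m<p$.
Since $p\ge 2g$, the group $\HFK(K)$ has rank $p$ \cite{Hed11,Ras07}.

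\subsection{Counting sinks.}

Let $\Sigma\subset Y$ be a compact orientable surface transverse to $F$, with $\del\Sigma\subset\mathrm{int}\, M$, that meets $N(K)$ in $n\ge2$ meridian disks.
Call these disks \emph{vertices}, and label them $1,\dots,n$ in the order in which $\del F$ meets them.
They divide $K$ into \emph{segments}.
The points of $\del\Sigma\cap F$ are \emph{punctures}.
An \emph{edge} is an arc of $\Sigma\cap F$ with both ends on $\del F$.
An edge joins vertices of opposite sign, so its two labels differ.

Cutting $F$ along the edges and the circles of $\Sigma\cap F$ gives \emph{faces}, which meet $\del F$ in \emph{corners}.
A \emph{sink} is a disk face without punctures all of whose corners, if it has any, run along a single segment.

Traverse the boundary of a face $f$ with the orientation induced by $F$.
An edge of $f$ is an \emph{ascent} if it runs from the lower label to the higher.
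Mark a meridian between vertices $n$ and $1$.
Let $a(f)$ be the number of ascents of $f$, let $b(f)$ be the number of points of the marked meridian in $f$, and put
\[
t(f)=\chi(f)-a(f)+b(f).
\]
The following count refines the usual ways of finding a Scharlemann cycle \cite{CGLS87,HM97}.
The use of an ordering is in the spirit of \cite{DH91}.

\begin{lem}
\label{lem:count}
We have $\sum_f t(f)=m$.
If $f$ is a sink, then $t(f)=1$.
Otherwise $t(f)$ is at most the number of punctures in $f$.
\end{lem}

\begin{proof}
Each edge is an ascent on exactly one of its two sides, so $\sum t(f)=\chi(F)+p=m$.

Suppose that $f$ contains $j$ punctures.
Each marked point of $f$ is followed along $\del F$ by a point labeled $1$.
That point either begins an ascent or is joined by an arc of $\Sigma\cap F$ to a puncture in $f$.
Likewise, each marked point is preceded by a point labeled $n$, which either ends an ascent or is joined to a puncture.
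Each puncture lies on only one arc, so $b(f)-a(f)\le\lfloor j/2\rfloor$.
Hence $t(f)\le j$ if $j\ge1$.

If $j=0$, then $t(f)\le1$, with equality exactly when $f$ is a disk and $a(f)=b(f)$.
This holds for a sink.
Conversely, suppose that it holds for $f$.
If $b(f)=0$, then each corner raises the label by one and each edge lowers it.
So each edge lowers it by exactly one, and $f$ is a sink.
If $b(f)>0$, then every marked corner is followed by an ascent and every ascent by a marked corner.
So all corners are marked, and again $f$ is a sink.
\end{proof}

\begin{lem}
\label{lem:planar}
Let $\Delta\subset Y$ be a disk or a sphere that meets $K$ and has at most $m-2$ punctures.
Then some edge of $\Delta\cap F$ cuts off a disk from $F$ that contains no puncture.
\end{lem}

\begin{proof}
Suppose not.
If a circle of $\Delta\cap F$ bounds a disk in $F$ without punctures, then surger $\Delta$ along an innermost such disk and keep a component that meets $K$.
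Repeating this, we may assume that there are no such circles.
There are at least two vertices, since a single vertex would force $p$ punctures.
Lemma \ref{lem:count} gives two sinks, and each has at least two corners.

Let $\sigma$ be a sink with $\ell \ge 2$ corners along a segment $H$.
A regular neighborhood of $\Delta\cup N(H)\cup\sigma$ is a punctured lens space of order $\ell$.
As $Y$ is irreducible, $\ell=p$.
Therefore our two sinks both have $p$ corners and lie along different segments.
Using both at once gives a submanifold of $Y$ with spherical boundary and first homology $\bZ/p\oplus\bZ/p$, which is impossible.
\end{proof}

\subsection{Core bands.}

Let $H$ be a properly embedded arc in a solid torus $V$, and put $V_H=V\smallsetminus N(H)$.
A \emph{Scharlemann disk} for $H$ is a properly embedded disk in $V_H$ whose boundary runs $\ell\ge2$ times along $H$, always in the same direction.
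Its boundary consists of $\ell$ corners along $H$ and $\ell$ edges in $\del V$.
The edges and the endpoints of $H$ form a graph in $\del V$.

\begin{lem}
\label{lem:annulus}
The graph of a Scharlemann disk does not lie in a disk in $\del V$.
If it misses an essential simple closed curve $\gamma\subset\del V$, then $\gamma$ winds $\ell$ times around $V$.
Two disjoint arcs in $V$ cannot have Scharlemann disks that miss each other and the other arc.
\end{lem}

\begin{proof}
The first claim holds because $V$ contains no punctured lens space.
For the second, Dehn fill $V$ along $\gamma$.
The graph then lies in a sphere, so the filled manifold has a lens space summand of order $\ell$.
That manifold is prime, and the winding number of $\gamma$ is the order of its first homology.
For the third claim, the two graphs would be disjoint and would each contain an essential cycle.
They would then lie in disjoint parallel annuli, and the filled manifold would have two lens space summands.
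\end{proof}

\begin{lem}
\label{lem:bigons}
Let $\sigma_1,\dots,\sigma_n$, $n\ge1$, be disjoint Scharlemann disks for $H$, and let $\mu$ be a meridian of $H$.
Then $H$ is boundary-parallel.
Moreover, there is an embedded rectangle in $V_H$, with its vertical sides in $\mu$, that contains a horizontal arc $a_i\subset\sigma_i$ for each $i$.
Closing $a_i$ by a chord of the meridian disk gives a core of $V$.
\end{lem}

\begin{proof}
The manifold $V_H$ is irreducible and has compressible boundary.
Attaching a 2-handle along $\mu$ gives $V$, which also has compressible boundary.
By Jaco's handle addition lemma \cite{Jac84}, the twice-punctured torus $\del V\cap V_H$ has a compressing disk $E$ in $V_H$.
The boundary of such a disk is either a meridian of $V$ or bounds a disk in $\del V$ containing $\del H$.
By Lemma \ref{lem:annulus}, it meets every Scharlemann disk.

Choose $E$ to meet $\bigcup\sigma_i$ minimally.
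An outermost arc in $E$ gives a boundary compression of some $\sigma_i$ into disks $\tau_1$ and $\tau_2$.
Each of them has a corner.
Indeed, one without corners could be pushed off $\sigma_i$, so its boundary would be inessential, and we could reduce the intersection with $E$.
If one of them has at least two corners, then replace $\sigma_i$ by it and start again.
The total number of corners drops, so eventually $\tau_1$ and $\tau_2$ have one corner each.
Either one shows that $H$ is boundary-parallel.

At that stage, the non-separating curves $\del\sigma_i$, $\del\tau_1$, and $\del\tau_2$ bound a pair of pants in the genus two surface $\del V_H$.
Its complement is therefore a pair of pants as well.
The other disks have at least two corners, so they are parallel to $\sigma_i$.
We now have $n$ parallel bigons, and arcs joining their corners lie in a common rectangle.
Each bigon extends across $N(H)$ to a properly embedded M\"obius band in $V$, whose center is a core of $V$.

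Finally, undo the replacements in reverse order.
An arc joining two corners of $\tau_1$ or $\tau_2$ can be isotoped within that disk, rel endpoints, into the disk $\sigma_i$ it came from.
These isotopies extend to ambient ones that fix the other arcs, and they carry the rectangle along.
\end{proof}

\begin{defin}
A {\bf core band} for $V_i$ of {\bf width} $r\ge1$ is an embedded rectangle $R\subset M$ with the following properties.
It meets $\del M$ in its two vertical sides, which lie in one meridian.
It meets $F$ transversely in $r$ horizontal arcs.
A horizontal arc and a chord of the meridian disk form a knot isotopic to the core of $V_i$.
\end{defin}

\noindent
The two ends of each arc of $R\cap F$ are $k_i$ steps apart among the $p$ points where $\del F$ crosses the meridian.
In particular, $r\le k_i$.
By Lemma \ref{lem:bigons}, a sink with at least two corners for any Heegaard torus gives a core band of width one for the solid torus that contains it.

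\begin{prop}
\label{prop:band}
For some $i$ there is a core band for $V_i$ whose width $r$ satisfies $k_i<m+2r$.
\end{prop}

\begin{proof}
The knot $K$ is hyperbolic, so it does not lie on a Heegaard torus.
Thin position therefore gives a Heegaard torus $T=\del V_1=\del V_2$ that meets $K$ and has no edge that is boundary-parallel in $F$ \cite{Gab87,Rie00,Bak06}.
Consider an innermost disk in $F$ bounded by a circle of $T\cap F$.
If the circle were essential in $T\smallsetminus K$, then compressing would give a sphere that violates Lemma \ref{lem:planar}.
So we may remove all such circles by isotopy.
By Lemma \ref{lem:count} there are at least $m$ sinks, and they are Scharlemann disks.

If some sink lies in a solid torus $V_i$ with $k_i<m$, then a band of width one suffices.
So assume that all sinks lie in $V_1$ and that $m\le k_1\le2m-6$.
By Lemma \ref{lem:annulus}, they lie along a single segment $H$.
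Apply Lemma \ref{lem:bigons} to them.
Number the points of $\mu\cap\del F$ cyclically, and name the sides of the rectangle so that each $a_i$ runs from some position $\theta_i$ on the left to position $\theta_i+k_1$ on the right.
The two sides are disjoint, so the $\theta_i$ lie among $k_1$ consecutive positions.

Put $d=\lfloor m/2\rfloor-2\ge1$.
A subset of $k_1$ consecutive integers in which no two differ by $d$ has at most $\max\{2d,k_1-2d\}<m$ elements.
Hence $\theta_j-\theta_i=d$ for some $i$ and $j$.
Take the part of the rectangle between $a_i$ and $a_j$, and push its horizontal sides outward off $F$.
Its boundary now meets $F$ in $d+1$ points on each vertical side and nowhere else.
Among the rectangles in $V_1\smallsetminus N(H)$ with this boundary, choose $R$ to meet $K$ minimally, and then to meet $F$ minimally.

Suppose that a circle or an edge of $R\cap F$ cuts off a disk from $F$ that misses $\del R$.
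This disk contains no edge or circle of $T\cap F$, so it lies in $V_1$.
In the case of an edge, its corner lies along a segment that meets $R$, and hence not along $H$.
An innermost such disk would therefore simplify $R$ within $V_1\smallsetminus N(H)$.
So there is none.
Apply Lemma \ref{lem:planar} to $R$ with collars of its vertical sides removed.
This disk has $2(d+1)\le m-2$ punctures, so it misses $K$.

Since $F$ is incompressible, $R\cap F$ contains no circles.
The points of $\del F$ on a vertical side all have the same sign, so every arc of $R \cap F$ runs from one side to the other.
Thus $R$ is a core band of width $r=d+1$, and $m+2r\ge2m-3>k_1$.
\end{proof}

\subsection{Floer homology of the knot and a core.}

We assume familiarity with sutured and link Floer homology, and we work over $\bF=\bZ/2$.
We use the following facts about a balanced sutured manifold $(N,\gamma)$ with connected boundary.

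\begin{enumerate}
\item[(a)]
Let $S\subset N$ be a properly embedded oriented surface without closed components.
Assume that each curve of $\del S$ meets $\gamma$ or is homologically essential in $R(\gamma)$.
Evaluating relative Chern classes on $S$ defines a grading, the \emph{$S$-grading}, in which $SFH(N,\gamma)$ is supported in the interval $[0,\frac12|\del S\cap\gamma|-\chi(S)]$ \cite{Juh08,Juh10}.
Homologous surfaces give gradings that differ by a constant.
\item[(b)]
Three sets of sutures related by a bypass triangle give an exact triangle \cite{EVZ17}.
If a curve $\alpha\subset\del N$ meets $\gamma$ twice, then there is also a surgery exact triangle.
Its terms come from $\gamma$, from the image of $\gamma$ under a Dehn twist along $\alpha$, and from attaching a contact 2-handle along $\alpha$ \cite{GW10,BS22}.
If $S$ misses the bypass disk or the curve $\alpha$, then all three maps preserve the $S$-grading, because they only relate relative $\mathrm{spin}^c$ structures that agree near $S$.
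\item[(c)]
Capping off a suture with a product 2-handle amounts to forgetting a basepoint.
It gives a spectral sequence from the old group to the new one.
\end{enumerate}

\noindent
Li and Ye used these triangles for the complement of an arc in \cite{LY22}, and we borrow that idea.

Fix a core band $R$ for $V_i$ of width $r$, and write $k=k_i$.
Let $C$ be the knot that runs along an arc of $R\cap F$ and then for $k$ steps along the meridian, pushed into the interior of $M$.
It is isotopic in $Y$ to the core of $V_i$, and it meets $F$ in $k$ points of the same sign.
Let $X$ denote the exterior of $K\cup C$.
Let $\HFL$ denote its sutured Floer homology with two meridional sutures on each boundary torus.

We call the grading by the class of $F$ the \emph{degree}.
Put $B=2p-m$.
The group $\HFK(K)$ lies in degrees $[0,B]$.
It is non-zero in degrees $0$ and $B$, as its Euler characteristic is $\Delta_\kappa(t)(t^p-1)/(t-1)$ up to a unit.

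A diagram for $K\cup C$ has basepoints $z,w$ for $K$ and $u,u'$ for $C$.
Forgetting $u$ or $u'$ gives a spectral sequence from $\HFL$ to $\HFK(K)\otimes\bF^2$.
The two limits are offset in degree by $C\cdot F=k$.
Normalize the degree on $\HFL$, and name $u$ and $u'$, so that the limits lie in $[0,B]$ and $[k,B+k]$, respectively.

\begin{lem}
\label{lem:drill}
The group $\HFL$ lies in degrees $[0,B+k]$, and for $0\le d<r$ we have
\[
\dim\HFL_d=2\dim\HFK_d(K).
\]
\end{lem}

\begin{proof}
Let $V$ be a regular neighborhood of the union of $R$ with the meridian disk.
It is a ball, through which $K$ passes from pole to pole, with a 1-handle attached at two feet on the equator.
Call the poles $w$ and $z$.
Put $N=M\smallsetminus V$.
Its boundary consists of the torus $\del V$, punctured at $w$ and $z$, and a tube along $K$.

Let $\alpha\subset\del V$ be the meridian of the 1-handle.
Let $e$ and $e'$ be arcs from $w$ to $z$ that cross the equator in the two gaps between the feet.
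For a loop $s\subset\del V\smallsetminus z$ based at $w$, let $\gamma(s)$ consist of a meridian of the tube and the two boundary curves of a neighborhood of $w\cup s$.
Write $A(s)=SFH(N,\gamma(s))$.
If three such loops bound a triangle that misses $z$, then their sutures form a bypass triangle supported near it.

We isotope $F$ within $M$ into three positions, and write $F_j$ for its intersection with $N$ in each.

In the first position, $F$ meets the 1-handle in $r$ strips, so $\chi(F_0)=\chi(F)+r$.
It meets $\del V$ in $p$ arcs from $w$ to $z$.
Those that run over the handle form two parallel families.
These cut the annulus $\del V\smallsetminus(e\cup e')$ into strips and two quadrilaterals.
Let $s_0$ and $s_1$ be the diagonals of the quadrilaterals that join $w$ to itself.
They differ by a Dehn twist along $\alpha$, and $\del F_0$ meets each $\gamma(s_j)$ in $2p$ points.
By (a), each $A(s_j)$ is supported in an interval of length $B-r$.

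For the second position, push the strips off the handle.
Now $F\cap V$ consists of $p$ half-disks, of which $k$ are parallel to $e'$, say, and $p-k$ to $e$.
Let $s_2$ and $s_3$ be the loops parallel to $e\cup e'$ that pass on either side of $z$.
Each of them bounds a triangle with $s_0$ and $s_1$.
The surface $F_1$ misses these triangles and $\alpha$.
So in the $F_1$-grading, each of $\HFK(K)$, $A(s_2)$, and $A(s_3)$ fits in a grading-preserving exact triangle with $A(s_0)$ and $A(s_1)$.
All five groups lie in $[0,B]$.
Since $\HFK_B(K)\ne0$, one of $A(s_0)$ and $A(s_1)$ is non-zero in degree $B$, so it vanishes in degrees less than $r$.
The same reasoning applies at the other end.
Hence
\begin{equation}
\label{eq:ends}
A(s_2)_d\cong A(s_3)_d\cong\HFK_d(K)\quad\textup{for } d<r \textup{ and for } d>B-r.
\end{equation}

For the third position, push the $k$ half-disks parallel to $e'$ across one foot of the handle.
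Now $F$ meets $\del V$ in $p$ arcs parallel to $e$ and $k$ circles parallel to $\alpha$, and $\chi(F_2)=\chi(F)-k$.
Let $s_4$ be the loop at $w$ that encloses $e\cup z$.
The sutures $\gamma(s_4)$ consist of two meridians of the tube and the curve $c$ that encloses $w\cup e\cup z$.
Let $\gamma'$ be the union of $\gamma(s_4)$ with two parallel copies of $\alpha$, placed next to $c$.
Capping off the suture $c$ in $(N,\gamma')$ gives $X$ with its meridional sutures.

The loops $s_2$, $s_3$, and $s_4$ bound a triangle that misses $F_2$.
An arc that crosses $c$ and the two copies of $\alpha$ gives another bypass triangle that misses $F_2$.
Its terms are $\gamma'$, $\gamma(s_4)$, and $\gamma(s_4)$.
In the $F_2$-grading, all of the groups in these two triangles lie in $[0,B+k]$.
The group $\HFL$ is non-zero in degrees $0$ and $B+k$.
By (c), its degree therefore agrees with the $F_2$-grading, it lies in $[0,B+k]$, and
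\[
\dim\HFL_d\le\dim SFH(N,\gamma')_d\le2\dim A(s_4)_d.
\]

In particular, $A(s_4)$ is non-zero in degrees $0$ and $B+k$.
So in the $F_2$-grading one of $A(s_2)$ and $A(s_3)$ lies in $[0,B]$ and the other in $[k,B+k]$.
As $r\le k$, \eqref{eq:ends} gives $A(s_4)_d\cong\HFK_d(K)$ for $d<r$.
This proves one inequality, and forgetting $u$ proves the other.
\end{proof}

Let $U=Y\smallsetminus N(C)$, a solid torus.
The winding number of $K$ in $U$ is $k$.
The next proof begins with Rasmussen's observation that a narrow knot Floer complex has no room for differentials \cite{Ras07}.

\begin{prop}
\label{prop:disk}
If $k<m+2r$, then $U$ has a meridian disk that meets $K$ in $k$ points of the same sign.
\end{prop}

\begin{proof}
Call the grading of $\HFL$ by $H_1(U)\cong\bZ$ the \emph{height}.
Choose conventions so that crossing $z$ lowers the degree by $p$, crossing $w$ raises it by $p$, and neither changes the height.
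Orient the height so that crossing $u$ lowers it.

Forgetting $z$ or $w$ gives a spectral sequence from $\HFL$ to $\HFK(C)\otimes\bF^2$.
Since $U$ is a solid torus, the limits occupy intervals $J_z$ and $J_w$ of $p$ consecutive heights.
These are offset by the winding number $k$.
We claim that $\HFL$ is supported in the smallest interval $J$ containing both.

Suppose instead that $\HFL$ is non-zero at a height $h\notin J$.
All degrees at this height are congruent modulo $p$, and both the $z$-differential and the $w$-differential are acyclic there.
If at most two consecutive degrees occurred, then the terms of these differentials that cross their basepoints once would be isomorphisms between them, in opposite directions.
This contradicts the fact that those terms anticommute.
So two degrees at height $h$ differ by at least $2p$.

We have $B+k-2p=k-m<2r$.
Hence one of those degrees is less than $r$ away from an end of $[0,B+k]$.
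Conjugation symmetry reverses degree and height and preserves $J$.
So we may assume that there is a non-zero homogeneous $y\in\HFL$ of degree $d<r$ and height $h\notin J$.

Give $\HFL$ the differential that allows disks to cross $z$ and $u$.
Its homology is $\widehat{HF}(Y)\otimes\bF^2$.
Filtering by degree gives a spectral sequence from $\HFK(K)\otimes\bF^2$, which collapses because both groups have rank $2p$.
By Lemma \ref{lem:drill}, the degree-preserving part of the differential vanishes in degree $d$.
Since $d<p$, it follows that $y$ is a cycle that is non-zero in homology.
On the other hand, the subcomplex of heights less than $\min J_z$ is acyclic.
Thus $h\ge\min J_z$.

The same argument applies to the dual of the complex that allows disks to cross $w$ and $u$.
Its differential does not raise the degree and does not lower the height, and we obtain $h\le\max J_w$.
So $h\in J$, and this contradiction proves the claim.

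The interval $J$ has length $p+k-1$.
The manifold $X$ is irreducible, since neither $K$ nor $C$ is null-homologous.
Sutured Floer homology detects its Thurston norm \cite{Ni09,FJR11}: the range of heights in $\HFL$ equals $p$ plus the norm of the class of a meridian disk of $U$.
That class therefore has norm at most $k-1$.
Take a norm-minimizing representative with coherently oriented boundary, which consists of $k$ meridians of $K$ and one curve in $\del U$.
Capping off the meridians gives a surface of Euler characteristic at least one.
Its component with boundary is the required disk.
\end{proof}

\subsection{Finding a $(1,1)$ position.}

The next argument is modeled on the destabilization of a closed braid at a vertex of valence one \cite{BM92}.

\begin{prop}
\label{prop:finish}
Suppose that $C$ is isotopic to the core of $V_i$ and meets $F$ in $k=k_i$ points of the same sign.
Suppose also that a meridian disk of its exterior meets $K$ in $k$ points of the same sign.
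\begin{enumerate}
\item If $k<m$, then $K$ is a $(1,1)$ knot.
\item If $\|\ell k\|>k-m$ for $2\le\ell\le p/m$, then either $K$ is a $(1,1)$ knot or there is a core band for the other Heegaard solid torus.
\end{enumerate}
\end{prop}

\begin{proof}
Consider pairs $(T,D)$, where $T$ splits $Y$ into a solid torus $V$ with core $C$ and a solid torus $U$ with meridian disk $D$.
Call such a pair \emph{good} if
\begin{itemize}
\item $K\cap V$ is a single boundary-parallel arc $H$;
\item $F\cap V$ has at most $k$ components, each with at least two corners along $H$; and
\item all points of $K\cap D$ have the same sign.
\end{itemize}
Arcs of $D\cap F$ from a vertex of $D$ to $\del D$ are \emph{spokes}.
The last condition implies that each vertex has $p$ spokes.
A vertex is \emph{outermost} if all other vertices lie in one of the $p$ sectors into which its spokes divide $D$.
The complement of that sector is the \emph{hull} of the vertex.
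If $D$ has a vertex, then it has an outermost one.

We first find a good pair.
Arrange that the given disk meets $F$ minimally on the boundary of $X$ and in no circles.
By the hypotheses on signs, all arcs of intersection are then spokes.
The spokes of an outermost vertex end at $p$ consecutive points of $F$ on the boundary of the disk.
These points visit the $k$ circles of $F\cap\del N(C)$ in cyclic order, so they visit each circle at least twice.
Adding a neighborhood of the hull to $N(C)$ gives the solid torus $V$ of a good pair.

Now choose a good pair that minimizes $(|K\cap D|,|\del D\cap F|,|T\cap F|)$ lexicographically.
Put $\tau=K\cap U$ and $S=F\cap U$.
If $\tau$ is boundary-parallel, then we are done, so assume that it is not.
Then $T\smallsetminus K$ is incompressible in $U\smallsetminus\tau$.
Indeed, a compression would place $\tau$ in a ball, where it is unknotted because $M$ is hyperbolic.
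In particular, $D$ has a vertex.

Next, $S$ has no disk components.
A disk with corners would make $\tau$ boundary-parallel, directly or by Lemma \ref{lem:bigons}.
A disk without corners would be parallel into $T$, and absorbing it into $V$ would contradict minimality.
But
\[
\chi(S)=\chi(F)+p-\chi(F\cap V)\ge m-k,
\]
so $k\ge m$.
This proves (1).

For (2), remove all circles from $D\cap F$ and choose an outermost vertex.
Its hull contains no arc of $D\cap F$ with both ends on $\del D$.
Otherwise we could push $T$ across an outermost half-disk, which attaches a band to $F\cap V$ and again contradicts minimality.
So the hull meets $\del D$ in an arc $\delta$ that crosses $F$ exactly $p$ times, always in the same direction.

Let $V'$ be the union of $V$ with a neighborhood of the hull, and let $T'=\del V'$.
This torus cuts $K$ into four segments $H$, $\tau_1$, $H'$, and $\tau_2$, in that order, where $H'$ is a short arc through the vertex.

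Suppose first that $T'$ has a sink outside $V'$.
It has a corner, since $S$ has no disk components.
If it has two or more, then it gives a core band for the other solid torus, as desired.
If it has just one, say along $\tau_1$, then add a neighborhood of it to $V'$ to obtain a solid torus $V''$.
The arc $H'$ has a bridge disk that misses $F$, so this is a cancellation of a pair of bridges, and $K\cap V''$ is again a boundary-parallel arc.
Each component of $F\cap V''$ contains a component of $F\cap V$.
One of the disks that make up $D\smallsetminus V''$ is a meridian disk of the complement.
We have found a good pair with fewer vertices, a contradiction.

It remains to rule out the case in which all sinks of $T'$ lie in $V'$.
Apply Lemma \ref{lem:count}, with the marked meridian on $\tau_2$.
The faces outside $V'$ have $t\le0$.
The faces in $V'$ have one ascent, from $H$ to $H'$, for each edge of $T\cap F$ that meets $\delta$.
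Let $j'$ be the number of these edges, and let $j''$ be the number of circles of $T\cap F$.
Then
\[
m\le\chi(F\cap V)-j'\le k-j''-j'.
\]
So $\delta$ meets at most $k-m$ components of $T\cap F$.
Follow $\delta$ until it first returns to a component, and close up the path along that component.
We obtain a simple closed curve $\gamma\subset T$ with $1\le|\gamma\cdot F|\le k-m$.
It is essential in $T$, because a curve that is null-homologous in $Y$ meets $F$ algebraically a multiple of $p$ times.

Lemma \ref{lem:count} also gives at least $m$ sinks.
Every face in $V'$ has corners along $H$, so the sinks are Scharlemann disks for $H$ that miss $\delta$, and hence miss $\gamma$.
They have at most $p$ corners in total, so one of them has $\ell$ corners, where $2\le\ell\le p/m$.
By Lemma \ref{lem:annulus}, $\gamma$ is homologous in $Y$ to $\pm\ell\,C$.
Thus $\|\ell k\|\le k-m$, contrary to hypothesis.
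\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Propositions \ref{prop:band} and \ref{prop:disk} supply the hypotheses of Proposition \ref{prop:finish} for some $i$.
If $k_i<m$, then we are done by part (1).
Otherwise $i=1$ and \eqref{eq:star} holds.
By part (2), either we are done or there is a core band for $V_2$.
Since $k_2<m$, Proposition \ref{prop:disk} and then part (1) apply to that band.
\end{proof}

\section{Two lens space surgeries.}
\label{sec:two}

We first recall the lattice attached to a lens space surgery.
We then determine which lattices can belong to two consecutive slopes, and finally we read off the slack and the core degrees.

\subsection{Changemakers and linear lattices.}
\label{ss:lattices}

A \emph{changemaker} is an integer vector $\sigma=(\sigma_0,\dots,\sigma_n)$ with $1=\sigma_0\le\dots\le\sigma_n$ and $\sigma_j\le1+\sigma_0+\dots+\sigma_{j-1}$ for all $j$.
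A lattice is \emph{linear} if it has a \emph{vertex basis} $x_1,\dots,x_n$, in which the norm $|x_i|=\ip{x_i}{x_i}$ is at least two, consecutive vertices pair to $-1$, and all other pairs are orthogonal.

\begin{thm}[Greene \cite{Gre13,Gre15}, McCoy \cite{McC17}]
\label{thm:greene}
If $p$ is a positive integer and $p$-surgery on $\kappa$ is a lens space, then there is a changemaker $\sigma$ of norm $p$ such that $\sigma^\perp\subset\bZ^{n+1}$ is linear and $2g(\kappa)=p-\sum\sigma_i$.
The entries of $\sigma$ greater than one are determined by the Alexander polynomial of $\kappa$.
The parameter of the dual knot is
\[
k=\sum_{i=1}^n p_{i-1}\ip{e_0}{x_i},
\]
where $p_0=1$ and $p_i$ is the Gram determinant of $x_1,\dots,x_i$.
\end{thm}

\noindent
The last assertion is \cite[Proposition 2.2]{Gre13}.
Any two vertex bases differ by reflections in vectors of norm two, an overall sign, and reversal, so the set $\{\pm k^{\pm1}\}$ does not depend on the choice.

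The lattice $\sigma^\perp$ has a \emph{standard basis} $v_1,\dots,v_n$.
If $\sigma_j=1+\sigma_0+\dots+\sigma_{j-1}$, then $v_j=2e_0+e_1+\dots+e_{j-1}-e_j$, and $v_j$ is \emph{tight}.
Otherwise $v_j=-e_j+\sum_{i\in A}e_i$, where $A\subset\{0,\dots,j-1\}$ is chosen greedily from the top so that $\sum_A\sigma_i=\sigma_j$.
In that case we say that $v_j$ \emph{contains} $e_i$ for $i\in A$.
It always contains $e_{j-1}$.
If it contains $e_i$, then it contains each $e_{i'}$ with $i<i'<j$ and $\sigma_{i'}=\sigma_i$.

We picture a linear lattice by writing $x_i=\nu_i-\nu_{i-1}$ for \emph{nodes} $\nu_0,\dots,\nu_n$.
The vertices of norm at least three are \emph{heavy}, and they divide the nodes into \emph{blocks}.
An \emph{arc} is a difference of two nodes, and it \emph{covers} the vertices between them.
The pairing of two arcs with different sets of ends is a sum of $\pm1$ for a shared end and $\pm(|x_i|-2)$ for each vertex $x_i$ that both cover.
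All of these terms have the same sign.

Suppose that $\sigma^\perp$ is linear.
We use three results from \cite[Sections 3 and 4]{Gre13}.
The standard basis vectors are arcs, so they form a spanning tree on the nodes.
At most one of them is tight.
Each non-tight one covers at most one heavy vertex, and no two of these cover the same heavy vertex.

It follows that two non-tight basis vectors pair to $\pm1$ if they share a node, and to zero otherwise.
We call them \emph{adjacent} in the first case.
Among these vectors there is no \emph{claw}, meaning a vector adjacent to three mutually non-adjacent ones, and there is no induced cycle of length greater than three.

A basis vector of norm two is a \emph{root}, and the other non-tight ones are \emph{heavy}.
The roots $e_{i-1}-e_i$ coming from a maximal run of equal entries of $\sigma$ form a \emph{string}.
Every vector of norm two lies in the span of a string.
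So the strings are spanning trees for the blocks that have more than one node.
Each heavy basis vector joins two consecutive blocks.

\subsection{Consecutive slopes.}

We write $7^{[n]}$ for $n$ entries equal to $7$.

\begin{prop}
\label{prop:lattice}
Let $\sigma^-=(\sigma_1,\sigma_2,\dots)$ be a changemaker with an entry greater than one, and let $\sigma^+=(1,\sigma_1,\sigma_2,\dots)$.
If both orthogonal complements are linear, then $\sigma^+$ is one of
\[
(1,1,1,2,5),\qquad(1,1,2,2,3,7^{[n]}),\qquad(1,1,2,3,4,7^{[n]}),\qquad n\ge0.
\]
\end{prop}

\begin{proof}
Call the two lattices $\Lambda^-\subset\Lambda^+$.
Basis vectors and adjacency refer to $\Lambda^+$ unless we say otherwise.
This lattice has no tight vector, so its blocks and heavy basis vectors alternate along a line.

Let $t\ge2$ be the number of entries of $\sigma^+$ equal to one.
The first string consists of $r_i=e_{i-1}-e_i$ for $1\le i<t$.
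For any other basis vector $v$, let $c(v)$ be the number of $e_0,\dots,e_{t-1}$ that it contains.
If $0<c(v)<t$, then $r_{t-c(v)}$ is the only $r_i$ adjacent to $v$.
As there are no claws, $c(v)\in\{0,1,t-1,t\}$.
In particular, $\sigma_t\in\{t-1,t\}$.

\medskip
\noindent\emph{The tight vector.}
The non-tight basis vectors of $\Lambda^-$ are basis vectors of $\Lambda^+$.
If $\Lambda^-$ had no tight vector, then $\sigma_t=t-1$, and its basis would be obtained by deleting $r_1$.
But $v_t$ and $r_2$ lie at opposite ends of $r_1$, so the result would be disconnected.
Hence $\Lambda^+$ has exactly one basis vector
\[
w=e_0+\dots+e_{j-1}-e_j
\]
with $j\ge2$.
The basis of $\Lambda^-$ is obtained by replacing $r_1$ and $w$ with the tight vector $w^-=w-r_1$.
Note that $w$ is orthogonal to every $r_i$.
For each other basis vector $v$ of $\Lambda^-$,
\[
\ip{w^-}{v}=\ip{w}{v}+\ip{e_1}{v}.
\]

Deleting $r_1$ and $w$ from the tree for $\Lambda^+$ leaves three subtrees, and the middle one contains an edge.
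Deleting $w^-$ from the tree for $\Lambda^-$ leaves two, with the same edges and the same adjacencies.
We conclude:
\begin{enumerate}
\item[(i)] In $\Lambda^+$, one of $r_1$ and $w$ is a \emph{leaf}, meaning that no other basis vector meets one of its ends.
\end{enumerate}
Let $L$ be either of the two subtrees in $\Lambda^-$.
It spans a set of consecutive blocks.
The arc $w^-$ has one end $\nu$ in $L$, and it covers the heavy vertices between $\nu$ and one extremity of $L$.
Say that a heavy basis vector is \emph{covered} if its heavy vertex is one of these.
Then:
\begin{enumerate}
\item[(ii)] $w^-$ pairs non-trivially with a string in $L$ exactly when that string spans the block of $\nu$.
\item[(iii)] Let $v\in L$ be heavy. If $v$ is covered, then $\ip{w^-}{v}$ is $\pm(|v|-1)$ or $\pm(|v|-2)$, according as $v$ ends at $\nu$ or not. If $v$ is not covered, then $\ip{w^-}{v}$ is $\pm1$ or $0$, respectively.
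\end{enumerate}

In $\Lambda^+$, at most two heavy basis vectors end in the block of the first string.
They are the ones with $0<c<t$.
Let $y$ be the one on the side of $w$, and let $x$ be the other, if it exists.
Thus $x$ is not adjacent to $w$.
From now on, let $L$ be the subtree containing $y$, and let $\beta$ be the block of $L$ in which $w$ ended.

\medskip
\noindent\emph{Case 1: $\sigma_t=t-1$.}
For $i<j$ we have $\ip{w}{v_i}=|v_i|-2$, so $|v_i|\le3$.
Hence $t=3$, and $v_3=e_1+e_2-e_3$ is adjacent to $r_1$ and $w$.
If $j>4$, then $v_4$ is $e_3-e_4$ or $e_2+e_3-e_4$.
The first gives a claw at $v_3$, and the second gives the induced cycle $r_2,r_1,v_3,w,v_4$.
So $j=4$.

By (i), $w$ is a leaf.
Any other neighbor of $w$ would therefore be a root adjacent to both $w$ and $v_3$, and there is no such root.
If $v_5$ existed, then it would contain $e_4$ and be orthogonal to $w$.
It would then contain exactly one of $e_0,\dots,e_3$, namely $e_2$ or $e_3$, giving a claw at $v_3$.
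Thus $\sigma^+=(1,1,1,2,5)$.

\medskip
In the remaining cases $\sigma_t=t$ and $w=v_t$.
The only root that can be adjacent to $w$ is $\rho=e_t-e_{t+1}$.
For a later basis vector $v$, we have $\ip{w}{v}=c(v)-\ip{e_t}{v}$.
We need one more observation:
\begin{enumerate}
\item[(iv)] Suppose that $c(y)=1$ and that $y$ does not contain $e_t$. Let $i>t$ be least such that $y$ contains $e_i$. Then either $v_i=\rho$ and it lies in $\beta$, or else $v_i=x$ and $\ip{x}{y}=0$.
\end{enumerate}
Indeed, if $c(v_i)>0$, then $v_i=x$ and $\ip{v_i}{y}=0$.
If $c(v_i)=0$, then $v_i$ is adjacent to $y$ at the node that $y$ shares with $w$, so it is a root adjacent to $w$.

\medskip
\noindent\emph{Case 2: $\sigma_t=t\ge3$.}
We show that this case does not occur.
Suppose first that a later vector has $c\ge2$.
Its pairing with $w$ shows that it has $c=2$, contains $e_t$, and equals $y$, and then $t=3$.
Now $r_1$ is not a leaf, and $L$ consists of $y$ and $\beta$.
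We have $\ip{w^-}{y}=2$ and $|y|\ge4$.
By (iii), $|y|=4$ and $y$ does not end at $\nu$.
So $\beta$ has more than one node, and it contains $\rho$.
But then $y$ contains $e_1,\dots,e_4$, and $|y|\ge5$.

So every later vector has $c\le1$.
Then $L$ contains $r_2$, and $\nu$ lies in its block by (ii).
By (ii) again, $\beta$ is a single node.
So $w^-$ pairs non-trivially with the heavy vector of $L$ that ends at $\beta$.
By (iii), either that vector is covered, in which case so is $y$, or else it ends at $\nu$ and equals $y$.
Either way $\ip{w^-}{y}\ne0$, so $y$ does not contain $e_t$.
Now both alternatives in (iv) fail: the first because $\beta$ is a single node, and the second because it gives a claw at $r_{t-1}$.

\medskip
\noindent\emph{Case 3: $\sigma_t=t=2$.}
Here $w^-=2e_1-e_2$.
The only later vectors containing $e_1$ are $x$ and $y$.
If $x$ exists, then it contains $e_2$, since it is orthogonal to $w$.

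Suppose that $y$ contains $e_2$ as well.
Then $\ip{w^-}{y}=1$, and no basis vector pairs to $\pm2$ with $w^-$.
If $\beta$ contains $\rho$, then $\nu\in\beta$, and $y$ is orthogonal to that string.
So (iii) gives $|y|=3$, although $y$ contains $e_1$, $e_2$, and $e_3$.
Otherwise $\beta$ is a single node, and by (ii) so is the block of $\nu$.
By (iii), no covered vector ends at $\nu$.
So nothing in $L$ is covered, $\nu$ is an extremity of $L$, and $w^-$ pairs non-trivially with only one vector of $L$.
But it does so with $y$ and with the neighbor of $w$ in $L$, and these are different.

Hence $y$ does not contain $e_2$.
We have $\ip{w^-}{y}=2$, so $y$ is covered, and (iv) applies.

Suppose that the first alternative in (iv) holds, so that $\nu\in\beta$.
The arcs $y$ and $w^-$ leave $\beta$ in the same direction and have the same pairing with each root of its string.
So $y$ ends at $\nu$, and $|y|=3$ by (iii).
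Thus $y=e_1+e_3-e_4$, and $\sigma^+$ begins $(1,1,2,2,3)$.
If $x$ existed, then it would contain $e_1$, $e_2$, and $e_3$.
It would be adjacent to $y$, and so it would be covered, contradicting (iii).
All later vectors are therefore orthogonal to $r_1$, $y$, and $\rho$.
Each contains all or none of $e_2,e_3,e_4$.
One that contains all of them is heavy and meets the far end of $w$, so $v_5=e_2+e_3+e_4-e_5$ is the only such vector.

Suppose instead that the second alternative holds.
Then $r_1$ is not a leaf, so $w$ is one, and $L$ consists of $y$ and $\beta$.
The vector $y$ contains no $e_i$ with $\sigma_i=2$, so $\beta$ is a single node.
Hence $y$ ends at $\nu$, $|y|=3$, and $y$ is the only neighbor of $w$.
This forces $x=v_3=e_1+e_2-e_3$ and $y=e_1+e_3-e_4$, so $\sigma^+$ begins $(1,1,2,3,4)$.
All later vectors are orthogonal to $r_1$, $w$, and $y$.
Each contains neither $e_1$ nor $e_2$, and both or neither of $e_3,e_4$.
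One that contains both is heavy and meets the far end of $x$, so $v_5=e_3+e_4-e_5$ is the only such vector.

In both alternatives, $\sigma_5=7$ if it exists, and each subsequent basis vector contains only vectors $e_i$ with $i\ge5$.
Suppose that the sevens were followed by a larger entry.
Its basis vector would contain at least two of them.
If it contained all of them, there would be a claw at $v_5$.
Otherwise there would be a claw at a root of their string.
\end{proof}

\subsection{The classification.}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The listed knots have two lens space surgeries \cite{BDH14}.
Conversely, suppose that $\kappa$ is not a torus knot and has two.
A satellite knot has at most one \cite{BL89,Wan89,Wu90}, so $\kappa$ is hyperbolic.
By \cite{CGLS87}, after mirroring, the two slopes are consecutive positive integers.
By Theorem \ref{thm:greene}, their changemakers $\sigma^-$ and $\sigma^+$ satisfy the hypotheses of Proposition \ref{prop:lattice}.
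In each case we select one of the two surgeries and compute its invariants from Theorem \ref{thm:greene}, noting that $m=1+\sum\sigma_i$.

For $\sigma^+=(1,1,1,2,5)$, a vertex basis is
\[
e_1-e_2,\quad e_0-e_1,\quad e_1+e_2-e_3,\quad e_4-e_0-e_1-e_2-e_3,
\]
and $k=2-7=-5$.

For $\sigma^+=(1,1,2,2,3,7^{[n]})$ we use $\sigma^-$, whose first coordinate vector is $e_1$.
A vertex basis is
\[
e_2-e_3,\quad e_1+e_3-e_4,\quad e_1-e_2-e_3+e_4,\quad e_2+e_3+e_4-e_5,\quad e_5-e_6,\ \dots,
\]
and $k=2+5=7$.

For $\sigma^+=(1,1,2,3,4,7^{[n]})$, a vertex basis is
\[
e_2-e_0-e_1,\quad e_1+e_3-e_4,\quad e_0-e_1,\quad e_1+e_2-e_3,\quad e_3+e_4-e_5,\quad e_5-e_6,\ \dots,
\]
and $k=-1+8=7$.

We obtain the following values.
\[
\begin{array}{c|cccc}
\sigma & p & m & k_2 & k_1\\ \hline
(1,1,1,2,5) & 32 & 11 & 5 & 13\\
(1,2,2,3,7^{[n]}) & 49n+18 & 7n+9 & 7 & 14n+5\\
(1,1,2,3,4,7^{[n]}) & 49n+31 & 7n+12 & 7 & 14n+9
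\end{array}
\]
In every row, $k_2<m$ and $k_1\le2m-6$.
In the first row only $\ell=2$ occurs in \eqref{eq:star}, and $\|26\|=6>k_1-m$.
In the other two rows, $p/m<7$ and $7k_1\equiv\pm1\pmod p$.
For $2\le\ell\le6$, the number $7\|\ell k_1\|$ is congruent to $\pm\ell$ modulo $p$ and is not equal to $\ell$.
So it is at least $p-6$, and
\[
\|\ell k_1\|>7n>k_1-m.
\]
Thus \eqref{eq:star} holds in all cases.

By Theorem \ref{thm:criterion}, the dual knot of the selected surgery is a $(1,1)$ knot.
Therefore $\kappa$ is doubly primitive with that framing \cite[Lemma 3]{BDH14}.
By \cite[Theorem 10]{BDH14}, a hyperbolic doubly primitive knot in $S^3$ with a second lens space surgery of adjacent integer slope is, up to mirroring, $W$ or some $B_n$.
\end{proof}

\begin{thebibliography}{CGLS87}

\bibitem[ALR18]{ALR18} B.~Audoux, A.~G. Lecuona, and F.~Roukema, \emph{On hyperbolic knots in $S^3$ with exceptional surgeries at maximal distance}, Algebr. Geom. Topol. \textbf{18} (2018).

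\bibitem[Bak06]{Bak06} K.~L. Baker, \emph{Small genus knots in lens spaces have small bridge number}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem[BDH14]{BDH14} K.~L. Baker, B.~G. Doleshal, and N.~Hoffman, \emph{On manifolds with multiple lens space fillings}, Bol. Soc. Mat. Mex. \textbf{20} (2014). Numbering as in arXiv:1308.5002.

\bibitem[BS22]{BS22} J.~A. Baldwin and S.~Sivek, \emph{Khovanov homology detects the trefoils}, Duke Math. J. \textbf{171} (2022).

\bibitem[Ber91]{Ber91} J.~Berge, \emph{The knots in $D^2\times S^1$ which have nontrivial Dehn surgeries that yield $D^2\times S^1$}, Topology Appl. \textbf{38} (1991).

\bibitem[Ber18]{Ber18} J.~Berge, \emph{Some knots with surgeries yielding lens spaces}, arXiv:1802.09722.

\bibitem[BM92]{BM92} J.~S. Birman and W.~W. Menasco, \emph{Studying links via closed braids V: the unlink}, Trans. Amer. Math. Soc. \textbf{329} (1992).

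\bibitem[BL89]{BL89} S.~A. Bleiler and R.~A. Litherland, \emph{Lens spaces and Dehn surgery}, Proc. Amer. Math. Soc. \textbf{107} (1989).

\bibitem[CGLS87]{CGLS87} M.~Culler, C.~McA. Gordon, J.~Luecke, and P.~B. Shalen, \emph{Dehn surgery on knots}, Ann. of Math. \textbf{125} (1987).

\bibitem[DH91]{DH91} A.~J. Duncan and J.~Howie, \emph{The genus problem for one-relator products of locally indicable groups}, Math. Z. \textbf{208} (1991).

\bibitem[EVZ17]{EVZ17} J.~B. Etnyre, D.~S. Vela-Vick, and R.~Zarev, \emph{Sutured Floer homology and invariants of Legendrian and transverse knots}, Geom. Topol. \textbf{21} (2017).

\bibitem[FS80]{FS80} R.~Fintushel and R.~J. Stern, \emph{Constructing lens spaces by surgery on knots}, Math. Z. \textbf{175} (1980).

\bibitem[FJR11]{FJR11} S.~Friedl, A.~Juh\'asz, and J.~Rasmussen, \emph{The decategorification of sutured Floer homology}, J. Topol. \textbf{4} (2011).

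\bibitem[Gab87]{Gab87} D.~Gabai, \emph{Foliations and the topology of 3-manifolds III}, J. Differential Geom. \textbf{26} (1987).

\bibitem[Gre13]{Gre13} J.~E. Greene, \emph{The lens space realization problem}, Ann. of Math. \textbf{177} (2013).

\bibitem[Gre15]{Gre15} J.~E. Greene, \emph{L-space surgeries, genus bounds, and the cabling conjecture}, J. Differential Geom. \textbf{100} (2015).

\bibitem[GLV18]{GLV18} J.~E. Greene, S.~Lewallen, and F.~Vafaee, \emph{$(1,1)$ L-space knots}, Compos. Math. \textbf{154} (2018).

\bibitem[GW10]{GW10} J.~E. Grigsby and S.~M. Wehrli, \emph{On the colored Jones polynomial, sutured Floer homology, and knot Floer homology}, Adv. Math. \textbf{223} (2010).

\bibitem[HM97]{HM97} C.~Hayashi and K.~Motegi, \emph{Only single twist on unknots can produce composite knots}, Trans. Amer. Math. Soc. \textbf{349} (1997).

\bibitem[Hed11]{Hed11} M.~Hedden, \emph{On Floer homology and the Berge conjecture on knots admitting lens space surgeries}, Trans. Amer. Math. Soc. \textbf{363} (2011).

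\bibitem[Jac84]{Jac84} W.~Jaco, \emph{Adding a 2-handle to a 3-manifold: an application to property R}, Proc. Amer. Math. Soc. \textbf{92} (1984).

\bibitem[Juh08]{Juh08} A.~Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. \textbf{12} (2008).

\bibitem[Juh10]{Juh10} A.~Juh\'asz, \emph{The sutured Floer homology polytope}, Geom. Topol. \textbf{14} (2010).

\bibitem[LMP]{LMP} T.~Li, Y.~Moriah, and T.~Pinsky, \emph{Tunnel number one knots satisfy the Berge conjecture}, arXiv:1701.01421.

\bibitem[LY22]{LY22} Z.~Li and F.~Ye, \emph{Instanton Floer homology, sutures, and Heegaard diagrams}, J. Topol. \textbf{15} (2022).

\bibitem[McC17]{McC17} D.~McCoy, \emph{Bounds on alternating surgery slopes}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[Ni09]{Ni09} Y.~Ni, \emph{Link Floer homology detects the Thurston norm}, Geom. Topol. \textbf{13} (2009).

\bibitem[OS05]{OS05} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology \textbf{44} (2005).

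\bibitem[Ras07]{Ras07} J.~Rasmussen, \emph{Lens space surgeries and L-space homology spheres}, arXiv:0710.2531.

\bibitem[Rie00]{Rie00} Y.~Rieck, \emph{Heegaard structures of manifolds in the Dehn filling space}, Topology \textbf{39} (2000).

\bibitem[SS26]{SS26} M.~Schmalian and S.~Sivek, \emph{Lens space surgeries on knots of small genus}, arXiv:2609.39260.

\bibitem[Wan89]{Wan89} S.~Wang, \emph{Cyclic surgery on knots}, Proc. Amer. Math. Soc. \textbf{107} (1989).

\bibitem[Wu90]{Wu90} Y.-Q. Wu, \emph{Cyclic surgery and satellite knots}, Topology Appl. \textbf{36} (1990).

\end{thebibliography}

\end{document}
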